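\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\De}{\Delta}
\newcommand{\di}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\ag}{\mathfrak{a}}
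\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\cdet}{cdet}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Spec}{Spec}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{\Large\bf The spherical local Langlands correspondence
for $\wh\gl_{m|n}$ at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Frenkel--Gaitsgory description of spherical modules at
the critical level to the affine Lie superalgebras $\wh\gl_{m|n}$.
For all $m\geqslant n\geqslant 1$ we construct an exact functor from
spherical modules to $GL_n$-equivariant quasi-coherent sheaves on an
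ind-scheme of unramified pseudo-differential operators. It becomes an
equivalence once the modules with zero Drinfeld--Sokolov reduction are
factored out, and it is itself an equivalence for $n=1$. All degrees of
atypicality are allowed. We deduce a Langlands parametrization of the
irreducible spherical modules with nonzero reduction. The proof also
shows that the Berezinian Segal--Sugawara vectors generate the center of
the vacuum module, as conjectured by Molev and Ragoucy.
\end{abstract}

\section{Introduction}

{\bf 1.1. Sugawara operators and spherical modules.}\quad
Let $\g=\gl_{m|n}$. Since $\gl_{m|n}\cong\gl_{n|m}$, we assume that
$m\geqslant n\geqslant 1$. At the critical level the affine Lie
superalgebra $\wh\g$ has the relations
\[
\big[x[r],y[s]\big]=[x,y][r+s]+r\,\delta_{r,-s}
\big((n-m)\str xy+\str x\,\str y\big).
\]
Let $V$ be its vacuum vertex superalgebra and $\z$ the center of $V$.
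Molev and Ragoucy \cite{MR} used the Manin matrix
$T=\big[\delta_{pq}\tau+(-1)^{\bar p}e_{pq}[-1]\big]$, where $\tau=-d/dt$,
to prove that the coefficients of the noncommutative Berezinian
$\Ber(1+uT)=\sum b_{kl}\,u^k\tau^{k-l}$ lie in $\z$. We collect them in
the pseudo-differential operator
\begin{equation}\label{Rc}
\Rc=\sum_{k\geqslant 0}b_{kk}\,\di^{\,m-n-k}.
\end{equation}
The Fourier coefficients of the fields $b_{kk}(z)$, the Sugawara operators,
act by endomorphisms on every smooth $\wh\g$-module. Our aim is to find
the geometry by which they control the representations.

For a simple Lie algebra the center is the algebra of functions on opers
\cite{FF}, and this fact underlies the local geometric Langlands
correspondence. The spherical case of the correspondence is a theorem of
Frenkel and Gaitsgory \cite{FG}: the Drinfeld--Sokolov reduction identifies
spherical modules with quasi-coherent sheaves on unramified opers.
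In the super case the center was found for $\gl_{1|1}$ in \cite{MM}
(see also \cite{Ad}), for $\gl_{2|1}$ in \cite{AN}, and for $\gl_{m|1}$ by
Adamovi\'c, Feigin and Nakatsuka \cite{AFN}. The introduction of \cite{AFN}
raises the problem of relating spherical modules to sheaves on a space of
pseudo-differential operators. This is the problem treated here.

Set $G_0=GL_m\times GL_n$. A smooth $\wh\g$-module at the critical level is
{\it spherical\/} if the action of $\g_{\bar0}[[t]]$ integrates to an
algebraic action of $G_0[[t]]$. We normalize the parity to be the eigenvalue
of $\sum_{a>m}e_{aa}[0]$ modulo $2$, and denote the category of
spherical modules by $\Cc$. No conformal grading is assumed.

\medskip
\noindent
{\bf 1.2. Unramified pseudo-differential operators.}\quad
Let $\Oc$ be the algebra of differential polynomials in even variables
$w_1,\dots,w_{m-n}$, $v_1,\dots,v_n$, $\xi_1,\dots,\xi_n$, and put
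\begin{equation}\label{R}
R=P+\sum_{s=1}^n v_s\,\di^{-1}\xi_s,\qquad
P=\di^{\,m-n}+w_1\di^{\,m-n-1}+\dots+w_{m-n}.
\end{equation}
The group $G=GL_n$ acts on $\Oc$ and preserves $R$: the $v_s$ span the vector
representation, the $\xi_s$ span its dual, and the $w_k$ are fixed.

We regard $\Oc$ as a commutative vertex algebra. An {\it $\Oc$-module\/} is
thus a module over the polynomial ring in the Fourier coefficients of
$w_k(z)$, $v_s(z)$, $\xi_s(z)$, such that these series have poles of finite
order on each vector. For a vector $x$, let $B_x$ be the quotient of the
polynomial ring by the annihilator of $x$. The equation $Ry=0$, written as
\begin{equation}\label{system}
Py+\sum_{s=1}^n v_s\,y_s=0,\qquad y_s'=\xi_s\,y\quad(s=1,\dots,n),
\end{equation}
defines a connection on $B_x((z))^m$ with the coordinates
$y,\dots,y^{(m-n-1)},y_1,\dots,y_n$. If $m=n$, the first equation
eliminates $y$. A connection on $B((z))^m$ is {\it unramified\/} if, locally
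on $\Spec B$, it has a fundamental matrix in $GL_m(B((z)))$. An $\Oc$-module
is {\it unramified\/} if \eqref{system} is unramified over every $B_x$.

Let $\Dc$ be the category of unramified $\Oc$-modules with a compatible
rational action of $G$. These are the equivariant quasi-coherent sheaves, in
the sense used in \cite{FG}, on the ind-scheme of unramified triples
$(w,v,\xi)$.

\medskip
\noindent
{\bf 1.3. The equivalence.}\quad
Write $\Psi_0$ for the principal Drinfeld--Sokolov reduction with respect to
$\gl_m\subset\g$. Call $M\in\Cc$ {\it generic\/} if $\Psi_0(M)\ne0$, and let
$\Nc$ be the Serre subcategory of the modules with $\Psi_0(M)=0$. Our main
result (Theorem~\ref{thm:main}) provides an exact functor $\Phi:\Cc\to\Dc$
which carries the action of $\Rc$ to that of $R$ and induces an equivalence
\begin{equation}\label{main}
\Cc/\Nc\ \cong\ \Dc.
\end{equation}
For $n=1$ we have $\Nc=0$, so that \eqref{main} describes all spherical
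modules over $\wh\gl_{m|1}$. In general $\Nc$ can be nonzero
(Remark~\ref{rem:last}), and we do not classify its objects.

It follows (Corollary~\ref{cor:irr}) that the generic irreducible spherical
modules are parametrized by the triples $(U,U',E)$, where
$U,U'\subset\CC((z))$ are subspaces with
\[
\dim U=m-r,\qquad \dim U'=n-r,\qquad U\cap U'=0
\]
for some $0\leqslant r\leqslant n$, and $E$ is an irreducible rational
representation of $GL_r$. The pair $(U,U')$ is the central character, and we
call $r$ its degree of atypicality. The datum $E$ has no counterpart for Lie
algebras, where the central character determines an irreducible spherical
module.

\medskip
\noindent
{\bf 1.4. The center and the typical locus.}\quad
Two structural results enter the proof. Theorem~\ref{thm:W} identifies the
reduction of $V$ along a principal nilpotent element of $\gl_m$ with
$(\Oc\ot A)^G$, for a simple vertex superalgebra $A$ depending only on $n$.
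This defines $\Phi$. It also gives $\z\cong\Oc^G$, and hence the conjecture of
\cite[Remark~3.4(ii)]{MR}. Theorem~\ref{thm:loc} shows that inverting one
element $\De\in\z$ turns $V$ into a localized tensor product of free fermions
and the critical vacuum modules for $\gl_m$ and $\gl_n$. Where $\De(z)$ is
invertible, \eqref{main} therefore reduces to the theorem of \cite{FG}. To
reach the atypical modules we use that the locus $\De(z)=0$ has infinite
codimension, so that no section of a finitely presented sheaf is supported
on it.

Several ingredients have earlier sources. The superalgebra $A$ has the
decomposition predicted for a large level limit of the kernel algebras of
Creutzig and Gaiotto \cite{CG}; see also \cite{FGa}. Our construction of it is a
critical level counterpart of the coset theorem of \cite{ACL}, and
Lemma~\ref{lem:oper} is a version of the link between the
Knizhnik--Zamolodchikov equation and opers found in \cite{CT}. Orbifold
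descriptions at the critical level related to Theorem~\ref{thm:W} are proved or
conjectured in \cite{Ad, AFN, CDS}. The proof of exactness adapts the translation
argument of \cite{ACF}. Away from the critical level, the Langlands duality
for $GL(m|n)$ is the subject of Gaiotto's conjectures; see \cite{BFT}.

\section{Vertex superalgebras over $\wh\gl_n$ at the level $1-n$}

Let $V_N$ be the critical vacuum module for $\gl_N$, with currents $J_{ab}$ and
center $\z_N$. By \cite{CM, CT, FF}, the coefficients of the column determinant
\[
D_N=\cdet\big(\tau+J[-1]\big)=\sum_{k=0}^N d_k\,\tau^{N-k},\qquad d_0=1,
\]
freely generate the differential algebra $\z_N$, and $D_N$ is the universal
oper when $\tau$ is read as $\di$. The Harish-Chandra projection is injective on
$\z_N$ and takes $D_N$ to $(\tau+J_{11}[-1])\cdots(\tau+J_{NN}[-1])$.

In the column determinant of a Manin matrix the factors may be arranged
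according to any ordering of the columns. Using the reverse ordering for the
Manin matrix $\tau-J^t[-1]$, we find that its determinant projects to
$(\tau-J_{NN}[-1])\cdots(\tau-J_{11}[-1])$. Hence
\begin{equation}\label{adj}
\cdet\big(\tau-J^t[-1]\big)=(-1)^ND_N^*,
\end{equation}
where the star denotes the formal adjoint.

\subsection{Weyl modules}

Let $\Kc_n$ be the category of smooth $GL_n[[t]]$-integrable modules over
currents $I_{ab}$, $1\leqslant a,b\leqslant n$, whose level is the form
$(1-n)\tr xy+\tr x\,\tr y$. The parity in these modules is the eigenvalue of
$\sum I_{aa}[0]$ modulo $2$. Let $E_\la$ be the irreducible $GL_n$-module of
highest weight $\la$ and $\UU_\la\in\Kc_n$ the Weyl module induced from it. The
Sugawara vector is $L=\frac12\sum I_{ab}[-1]I_{ba}[-1]$, and $L_0$ acts on the
top of $\UU_\la$ by $h_\la=\frac12(\la,\la+2\rho)$, where
$\rho=(\frac{n-1}2,\dots,\frac{1-n}2)$.

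\begin{lem}\label{lem:ss}
The modules $\UU_\la$ are irreducible, and every object of $\Kc_n$ is a
direct sum of them.
\end{lem}

\begin{proof}
The trace current has nonzero level, so irreducibility is a question about
$\wh\sll_n$. Let $\chi$ be the skew-symmetric function such that
$\chi(\mu+\rho)$, for dominant $\mu$, is the character of $\UU_\mu$ with the
top in degree zero. By the determinant formula for generalized Verma
modules \cite{GK}, the characters of the proper terms of the Jantzen
filtration of $\UU_\la$ add up to $\sum q^{kr}\chi(\la+\rho-r\alpha)$. The sum
is over the roots $\alpha$ and the positive integers $k,r$ with
$r=(\la+\rho,\alpha)+k$. Since
$s_\alpha(\la+\rho-r\alpha)=\la+\rho+k\alpha$, the terms labeled by
$(\alpha,k,r)$ and $(-\alpha,r,k)$ cancel. So $\UU_\la$ is irreducible.

An extension with quotient $\UU_\la$ and submodule $\UU_\mu$ splits if
$h_\la\leqslant h_\mu$, because the top of the quotient lifts to the lowest
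generalized eigenspace of $L_0$. Contragredient duality gives the other case.
Finally, a finitely generated object is a quotient of a module with a finite
Weyl filtration.
\end{proof}

Call a vector {\it primary\/} if it is killed by all $I_{ab}[r]$ with $r>0$,
and write $I_-N$ for the span of the $I_{ab}[r]N$ with $r<0$. By the lemma, any
$N\in\Kc_n$ is the direct sum of $I_-N$ and the space of primary vectors.

\subsection{The superalgebra of horizontal sections}

Let $\Fc_n$ be generated by free fermions $\psi_a,\psi^*_a$ with
$\psi_a(z)\psi_b^*(w)\sim\delta_{ab}/(z-w)$. The vertex superalgebra
$\Bc=V_n\ot\Fc_n$ belongs to $\Kc_n$ with respect to the currents
$I_{ab}=J_{ab}+{:}\psi_a\psi_b^*{:}$. Its derivation $\nabla=\di-L_{-1}$
commutes with all $I_{ab}[r]$ and coincides with $\di$ on $\z_n$.

\begin{lem}\label{lem:oper}
We have $D_n(\nabla)\,\psi_a=0$ and $D_n^*(\nabla)\,\psi^*_a=0$.
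\end{lem}

\begin{proof}
The vector $D_n(\nabla)\psi_a=\sum d_k\nabla^{n-k}\psi_a$ is primary, so it is
enough to show that it lies in $I_-\Bc$. As $L_{-1}\Bc\subset I_-\Bc$, we may
replace $\nabla$ by $\di$. There is an isomorphism
\begin{equation}\label{coinv}
\Bc/I_-\Bc\cong\Fc_n,\qquad u\ot f\mapsto S(u)f.
\end{equation}
Here $u\in V_n={\rm U}(t^{-1}\gl_n[t^{-1}])$, the map $S$ is the antipode, and
$J_{ab}$ acts on $\Fc_n$ as $F_{ab}={:}\psi_a\psi^*_b{:}$. Let $\tau$ act as
$\di$ and set $S(\tau)=-\tau$. Reversing the order of the columns gives
$S(D_n)=(-1)^nD_n$. Hence $S(d_k)\in\z_n$, and taking adjoints we get from
\eqref{adj}
\[
\sum_k S(d_k)\,\tau^{n-k}=(-1)^nD_n^*=\cdet\big(\tau-J^t[-1]\big).
\]
Expand this determinant with the column $a$ in the rightmost position. Each
entry of that column kills $\psi_a$, since
$F_{ab}[-1]\psi_a=\delta_{ab}\,\di\psi_a$. This proves the first relation. The
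second follows by \eqref{adj} and the automorphism $J\mapsto-J^t$,
$\psi\leftrightarrow\psi^*$.
\end{proof}

Let $\Pc$ be the algebra of differential polynomials in $v_1,\dots,v_n$ with the
Wronskian $\Wr(v)$ inverted. Identify $\z_n$ with $\Pc^G$ by letting $D_n$ be the
monic operator of order $n$ which kills the $v_s$. The Wronskian matrix gives
$\Pc\cong\CC[G]\ot\z_n$. Define $v_s^\vee\in\Pc$ by
$\sum_sv_s^{(j)}v_s^\vee=\delta_{j,n-1}$ for $0\leqslant j<n$. These elements
form a fundamental system for $D_n^*$, and
$D_n^{-1}=\sum v_s\di^{-1}v_s^\vee$. Put
\[
\wh\Bc=\Pc\ot_{\z_n}\Bc,\qquad A=\ker\big(\nabla:\wh\Bc\to\wh\Bc\big).
\]
Then $A$ is a $G$-stable vertex subalgebra which contains the $I_{ab}$ and has
the conformal vector $L$.

\begin{prop}\label{prop:A}
Multiplication gives an isomorphism $\Pc\ot A\cong\wh\Bc$, so that
$\Bc=(\Pc\ot A)^G$. The vertex superalgebra $A$ is simple, and
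\begin{equation}\label{dec}
A\cong\bigoplus_\la E_\la^*\ot\UU_\la
\end{equation}
under $G$ and the currents $I_{ab}$, summed over all dominant weights.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:oper} we can write
\begin{equation}\label{phi}
\psi_a=\sum_s v_s\,\phi_{as},\qquad \psi_a^*=\sum_s v_s^\vee\,\phi^*_{as}
\qquad\text{with}\quad \phi_{as},\phi^*_{as}\in A.
\end{equation}
So the multiplication map is surjective. It is injective because $\wh\Bc$ is
torsion free over $\Pc$, the fraction field of $\Pc$ has the field of constants
$\CC$, and horizontal vectors which are independent over the constants are
independent over the field. We also see that $A$ is generated by $I$, $\phi$
and $\phi^*$.

Give $J_{ab}$ the degree $1$, the fermions the degree $\frac12$, and
$v_s^{(j)}$ the degree $j+\frac{1-n}2$. Then $\phi$ and $\phi^*$ have degree
$\frac n2$, so the grading on $A$ is given by $L_0$. Let $A_\la$ and
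$\Bc_\la=(\Pc\ot A_\la)^G$ be the multiplicity spaces of $\UU_\la$ in $A$ and
$\Bc$. The latter is a free $\z_n$-module of rank $\dim A_\la$. Since $\Fc_n$ is
the lattice vertex superalgebra of $\ZZ^n$, it follows from \eqref{coinv} and the
Weyl denominator formula that $\Bc_\la$ has the Hilbert series
\[
q^{(\la,\la)/2}\prod_{\alpha>0}\big(1-q^{(\la+\rho,\alpha)}\big)
\prod_{k\geqslant1}(1-q^k)^{-n}.
\]
For $\la=0$ this is the series of $\z_n$. The ratio of the two series at $q=1$
gives $\dim A_\la=\dim E_\la$.

For $x\in\Bc$, the smallest subspace $X\subset\Pc$ with $x\in X\ot A$ is a
$G$-module; call its highest weights the {\it types\/} of $x$. Let
$e^\la\in\Fc_n$ be the lattice vector of a dominant weight $\la$. For a
fundamental weight the vector $e^{\omega_k}=\psi_1\cdots\psi_k$ is primary. Its
space $X$ is a nonzero polynomial representation of degree $k$ and of dimension
at most $\binom nk$, so its only type is $\omega_k$. Likewise the only type of
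$e^{-\omega_n}$ is $-\omega_n$. Every $e^\la$ is an iterated vertex algebra
product of these vectors. Hence its types $\mu$ satisfy $\mu\leqslant\la$.

By \eqref{coinv}, the primary component of $e^\la$ is a nonzero element of
$\Pc\ot A_\la\ot E_\la$. Its coefficients in $\Pc$ have the degree
$\frac12(\la,\la)-h_\la=-(\la,\rho)$. But $E_\mu$ occurs in $\CC[G]\ot\z_n$
only in degrees $\geqslant-(\mu,\rho)$. So this component has the type $\la$.
Thus $A_\la$ contains $E^*_\la$, which proves \eqref{dec}.

As $h_\la>0$ for $\la\ne0$, there is a largest proper ideal $N\subset A$. It is
$G$-stable and does not contain $\UU_0$. If $N\ne0$, then $(\Pc\ot N)^G$ is a
nonzero ideal of $\Bc$, and so has the form $N_0\ot\Fc_n$. The ideal $N_0$
contains a nonzero vector killed by $t\,\gl_n[t]$. The zero mode of the quadratic
Sugawara field vanishes on $V_n$ and acts on this vector as the Casimir element.
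Therefore the vector lies in $\z_n$ and generates a copy of $\UU_0$, a
contradiction.
\end{proof}

\subsection{Equivariant modules}

Put $K=\CC[z^{\pm1},w^{\pm1},(z-w)^{-1}]$ and let $A'$ be the graded dual of
$A$. The matrix coefficients $\langle\ell,Y(a,z)Y(a',w)a''\rangle$ define a
$K$-valued pairing between $K\ot A'$ and $A^{\ot3}$. The next lemma is a
pointwise form of the nondegeneracy of simple vertex algebras \cite{Li}.

\begin{lem}\label{lem:nd}
For linearly independent $\theta_1,\dots,\theta_p\in A^{\ot3}$ there exist
$\ell_1,\dots,\ell_p\in K\ot A'$ with
$\langle\ell_i,\theta_j\rangle=\delta_{ij}$.
\end{lem}

\begin{proof}
Fix distinct nonzero numbers $z_0,w_0$. Let $N\subset A^{\ot3}$ consist of the
elements all of whose matrix coefficients vanish at $(z_0,w_0)$. By the
Nullstellensatz it suffices to prove that $N=0$. Take $u\in A$ and a rational
function $f(x)$ with finite poles only at the points $c=z_0,w_0,0$. By the
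residue theorem, $N$ is stable under
$\sum_c{\rm Res}_{x=c}\,f(x)Y(u,x-c)$, where the three terms act in the three
tensor factors. The expansions of $f$ at these points can be prescribed
independently to any finite order. So $N$ is a submodule of $A^{\ot3}$. This
module is irreducible by Proposition~\ref{prop:A}, and $1\ot1\ot1\notin N$.
\end{proof}

For a rational $G$-module $X$ set $X^\sharp=(X\ot A)^G$. By
Lemma~\ref{lem:ss} and \eqref{dec}, this is an equivalence between rational
$G$-modules and $\Kc_n$, with $E_\la^\sharp=\UU_\la$.

\begin{prop}\label{prop:sharp}
Let $\Qc$ be a commutative differential algebra with a rational action of $G$
by automorphisms.

{\rm(i)} Every vertex subalgebra of $\Qc^\sharp$ containing the $I_{ab}$ equals
$\Qc_1^\sharp$ for a $G$-stable differential subalgebra $\Qc_1\subset\Qc$.

{\rm(ii)} The functor $X\mapsto X^\sharp$ is an equivalence between
$G$-equivariant $\Qc$-modules and the $\Qc^\sharp$-modules which belong to
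$\Kc_n$.
\end{prop}

\begin{proof}
Let $\Yc:\UU_\la\ot\UU_\mu\to X^\sharp((z))$ be a linear map satisfying the
Jacobi identity with the currents $I_{ab}$. We claim that $\Yc=y\ot Y_A$ for a
unique $G$-map $y:E_\la\ot E_\mu\to X((z))$.

Since the Weyl modules are irreducible, $\Yc$ is determined by its top component
$E_\la\ot E_\mu\to(X^\sharp/I_-X^\sharp)((z))$, which is $\gl_n$-equivariant. For
$X=E_\nu$ and constant $y$, the top component of $y\ot Y_A$ equals
$z^{h_\nu-h_\la-h_\mu}\,\Gamma(y)$, where $\Gamma$ is a linear operator on the
finite-dimensional space $\Hom_G(E_\la\ot E_\mu,E_\nu)$. Lemma~\ref{lem:nd}, with
the vacuum vector in the middle factor, shows that $\Gamma$ is injective. So
$\Gamma$ is invertible. Only finitely many $\nu$ occur, and the claim follows.

For (i), write the subalgebra as $\Qc_1^\sharp$ with a $G$-submodule $\Qc_1$. By
uniqueness, the product $\Qc_1\ot\Qc_1\to(\Qc/\Qc_1)((z))$ vanishes, as required.

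For (ii), let $N=X^\sharp$ carry a $\Qc^\sharp$-module structure. The claim gives
a unique $G$-map $Y_X:\Qc\ot X\to X((z))$ with $Y_N=Y_X\ot Y_A$, and
$Y_X(1,z)={\rm id}$. By \cite[Ch.~5]{FB}, this is a module structure provided
that the series
\begin{equation}\label{three}
Y_X(f,z)Y_X(g,w)x,\qquad Y_X(g,w)Y_X(f,z)x,\qquad Y_X\big(Y(f,z-w)g,w\big)x
\end{equation}
are always the three expansions of one element of
$X[[z,w]][z^{-1},w^{-1},(z-w)^{-1}]$. Let $(f_i)$, $(g_j)$ and $(x_k)$ be bases of
irreducible $G$-submodules of $\Qc$, $\Qc$ and $X$. Choose nonzero invariants
$\sum f_i\ot a_i$, $\sum g_j\ot a_j'$ and $\sum x_k\ot a''_k$. The corresponding
three series in $N$ are the expansions of one element. The tensors
$a_i\ot a'_j\ot a''_k$ are linearly independent. Applying the dual functionals of
Lemma~\ref{lem:nd} to that element, we get the required property of
\eqref{three} for each triple $f_i,g_j,x_k$. Finally, uniqueness shows that a
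$G$-map $\vp$ respects $Y_X$ if and only if $\vp^\sharp$ respects $Y_N$.
\end{proof}

\section{Drinfeld--Sokolov reduction for $\wh\gl_{m|n}$}

From now on $i,j$ run over the $m$ even indices and $a,b$ over the $n$ odd
indices whenever they label matrix units. The subscripts in $V_m$, $V_n$, $D_m$,
$D_n$ distinguish the two summands of $\g_{\bar0}$ even when $m=n$.

For a finite-dimensional $G_0[[t]]$-integrable $\g[t]$-module $E$, graded by the
powers of $t$, let $\VV_E\in\Cc$ be the induced module. It has a finite
filtration by {\it Weyl modules}, that is, by modules $\VV_{E'}$ with
$t\g[t]E'=0$. In a spherical module $\g[t]$ acts locally finitely and $t\g[t]$
acts locally nilpotently. Hence every finitely generated object of $\Cc$ is a
quotient of some $\VV_E$.

\subsection{Free fermions and the Berezinian}

Let $\Fc$ be generated by $mn$ pairs of free fermions $\psi_{ia},\psi^*_{ia}$ of
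conformal weights $1$ and $0$, and put $\wt V=V_m\ot V_n\ot\Fc$. The free fermion
realization \cite{QS} specializes at the critical level to a homomorphism
$V\to\wt V$ given by
\begin{equation}\label{ff}
\begin{aligned}
e_{ia}&\mapsto\psi_{ia},\qquad
e_{ij}\mapsto J_{ij}+\sum_a{:}\psi_{ia}\psi^*_{ja}{:},\qquad
e_{ab}\mapsto-J_{ba}-\sum_i{:}\psi_{ib}\psi^*_{ia}{:},\\
e_{ai}&\mapsto\sum_jJ_{ji}\psi^*_{ja}-\sum_bJ_{ba}\psi^*_{ib}
+\sum_{j,b}{:}\psi^*_{ja}\psi_{jb}\psi^*_{ib}{:}+(n-m)\,\di\psi^*_{ia},
\end{aligned}
\end{equation}
where the colons denote Wick ordering. We call the eigenvalue of
$\sum e_{ii}[0]$ the {\it charge}.

\begin{lem}\label{lem:ber}
The homomorphism \eqref{ff} is injective. It maps $\z$ into $\z_m\ot\z_n$ and
takes the operator \eqref{Rc} to $D_n^{-1}D_m$.
\end{lem}

\begin{proof}
Filter $\wt V$ by the degree in $J$ and $\psi$. The associated graded map is the
jet prolongation of a map of affine superspaces. That map is an isomorphism over
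the dense open set where the linear operator
$\psi^*_{ia}\mapsto\sum J_{ji}\psi^*_{ja}-\sum J_{ba}\psi^*_{ib}$ is invertible.
This gives injectivity.

The image of $x\in\z$ commutes with the $\psi_{ia}$, so it involves no $\psi^*$.
Having charge zero, it involves no $\psi$ either, and so lies in $\z_m\ot\z_n$.
It is therefore obtained from $x$ by projecting along the right ideal generated by
the $e_{ia}[r]$, $r<0$, and substituting $e_{ij}\mapsto J_{ij}$,
$e_{ab}\mapsto-J_{ba}$. This projection is multiplicative on the elements of charge
zero, also when $\tau$ is adjoined.

Write $Z=1+uT$ in blocks $Z_{00},Z_{01},Z_{10},Z_{11}$. By
\cite[Corollary~2.16]{MR}, the series $(\Ber Z)^{-1}$ is the column determinant of
$(Z_{00}-Z_{01}Z_{11}^{-1}Z_{10})^{-1}$ times the row determinant of $Z_{11}$.
The projection kills $Z_{01}Z_{11}^{-1}Z_{10}$, and
$\cdet(Z_{00}^{-1})=(\cdet Z_{00})^{-1}$ by the same corollary with $n=0$. Hence
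$\Ber Z$ projects to $u^{m-n}D_n^{-1}D_m$, evaluated at $\tau+u^{-1}$. It remains
to compare the terms free of $\tau$.
\end{proof}

\subsection{Exactness of the reduction}

The element $x_0=\sum(m-i)e_{ii}$ defines a good $\ZZ$-grading of $\g$ for
$f=\sum_{i<m} e_{i+1,i}$. Its positive part is $\n=\n_0\oplus\n_1$, where $\n_0$ is
spanned by the $e_{ij}$ with $i<j$ and $\n_1$ by the $e_{ia}$ with $i<m$. Let
$C(M)$ and $C_0(M)$ be the Drinfeld--Sokolov complexes of $M$ for $\n$ and $\n_0$,
with the character defined by $f$. Let $\Psi(M)$ and $\Psi_0(M)$ be their
cohomology in degree zero. We denote the odd ghosts for $\n_0$ by
$\vp^{ij},\vp_{ij}$ and the even ghosts for $\n_1$ by $\gamma^{ia},\beta_{ia}$;
those with upper indices have cohomological degree $1$. On these complexes
{\it weight\/} means the conformal weight shifted by $-x_0$.

We use the following facts from \cite[Theorem~4.1 and its proof]{KW}. The ghosts
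of degree $1$ and the ghost-corrected currents of $\g_{\leqslant0}$ freely
generate a quasi-isomorphic subalgebra $C^-\subset C(V)$, and all these generators
have positive weight. The cohomology of $C^-$ is concentrated in degree zero. The
vertex superalgebra $\Wc=\Psi(V)$ is freely generated by
\begin{equation}\label{gens}
I_{ab},\qquad u_1,\dots,u_m,\qquad G^+_a,\qquad G_a^-,
\end{equation}
corresponding to the basis $-e_{ba}$, $f^{k-1}\in\gl_m$, $e_{ma}$, $e_{a1}$ of the
centralizer of $f$. The weights of $I_{ab}$, $u_k$, $G^+_a$, $G^-_a$ are $1$, $k$,
$1$, $m$. The same spectral sequence applies to a Weyl module $\VV_E$, because its
first differential does not involve $E$. It provides homogeneous classes
$\wt e\in\Psi(\VV_E)$, with $e$ running over a basis of $E$, such that
\begin{equation}\label{pbw}
\text{the ordered monomials }\ g^1_{(k_1)}\cdots g^p_{(k_p)}\,\wt e,\quad k_l<0,
\ \text{ form a basis of }\Psi(\VV_E),
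\end{equation}
where the $g^l$ are among the generators \eqref{gens}.

For Lie algebras it is known at any level that the reduction of a spherical module
is concentrated in degree zero \cite{Ar, FG2}. This applies to $C_0(M)$ for
$M\in\Cc$. Below we identify $\psi_a=\psi_{ma}$ and $\psi^*_a=\psi^*_{ma}$.

\begin{prop}\label{prop:ds}
{\rm(i)} For a $V_m\ot V_n$-module $M_0$ there is a natural isomorphism
$\Psi(M_0\ot\Fc)\cong\Psi_0(M_0)\ot\Fc_n$. It is compatible with an isomorphism of
graded vertex superalgebras $\Psi(\wt V)\cong\z_m\ot\Bc$, which takes the classes
of the elements of $\z_m\ot\z_n$, of $\psi^*_a$ and of $I_{ab}$ to the elements
with the same names.

{\rm(ii)} For $M\in\Cc$ the cohomology of $C(M)$ is concentrated in degree zero,
and $\Psi(M)=0$ if and only if $\Psi_0(M)=0$. In particular, $\Psi$ is exact on
$\Cc$.
\end{prop}

\begin{proof}
(i) The differential of $C(M_0\ot\Fc)$ is $\delta_0+\delta_1+\delta_2$. Here
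$\delta_0$ is the differential of $C_0(M_0)$. The operator $\delta_1$ is the Koszul
differential $\beta_{ia}\mapsto\psi_{ia}$, $\psi^*_{ia}\mapsto\pm\gamma^{ia}$ on
the fields with $i<m$, whose cohomology is $\CC$. Finally,
$\delta_2=(\sum\vp^{ij}\ell_{ij})_{(0)}$, where $\ell_{ij}$ is the current by which
$e_{ij}$ acts on the fermions and the even ghosts.

We have $\ell_{ij}=\delta_1\sigma_{ij}$ with
$\sigma_{ij}=\sum_a\beta_{ia}\psi^*_{ja}$. The fields $\sigma_{ij}$ anticommute, and
$\ell_x(z)\sigma_y(w)\sim\sigma_{[x,y]}(w)/(z-w)$ for $x,y\in\n_0$. Therefore, as in
\cite{Ka}, the operator $\Theta=(\sum\vp^{ij}\sigma_{ij})_{(0)}$ satisfies
\[
[\Theta,\delta_1]=\delta_2,\qquad[\Theta,\delta_2]=-2[\Theta,\delta_0],\qquad
[\Theta,[\Theta,\delta_0]]=0.
\]
It is a derivation of the algebra of ghosts and fermions. It kills
$\vp^{ij},\beta_{ia},\psi^*_{ja}$ and maps the other generators to polynomials in
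these, so it is locally nilpotent. Thus
$e^\Theta(\delta_0+\delta_1)e^{-\Theta}=\delta_0+\delta_1+\delta_2$. The K\"unneth
formula and the isomorphism $\z_m\cong\Psi_0(V_m)$ of \cite{FF} give both
isomorphisms.

The operator $\Theta$ preserves weights and kills $\z_m\ot\z_n$ and $\psi_a^*$. It
also kills the cocycle representing $I_{ab}$, which equals
$J_{ab}+{:}\psi_a\psi^*_b{:}+\delta_1\sum_{i<m}\beta_{ia}\psi^*_{ib}$. This
proves (i).

(ii) Let $\Fc'$ be generated by auxiliary fermions $\psi_{ia},\psi^*_{ia}$ with
$i<m$. Let $\n$ act on it by the currents $\varrho(e_{ia})=\psi_{ia}$ and
$\varrho(e_{ij})=\sum_a\psi_{ia}\psi^*_{ja}$, where now $\psi^*_{ma}=0$. We compute
the cohomology of $C(M\ot\Fc')$, for the diagonal action, in two ways.

Consider the zero mode of $\sum_{i<m,\,a}e_{ia}\psi^*_{ia}$. It is a sum of
commuting operators of square zero, almost all of which kill a given vector, so it
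can be exponentiated. With a suitable sign, conjugation by the exponential fixes
the diagonal currents of $\n_0$ and takes $e_{ia}+\psi_{ia}$ to $\psi_{ia}$. The
argument of (i) now gives
\begin{equation}\label{way1}
H^\bullet\big(C(M\ot\Fc')\big)\cong H^\bullet\big(C_0(M)\big).
\end{equation}

On the other hand, $C(M\ot\Fc')$ is the space $C(M)\ot\Fc'$ with the differential
$\delta+\mu_{(0)}$. Here $\delta$ is the differential of $C(M)$, and
$\mu\in\mathcal A=C^-\ot\Fc'$ pairs the ghosts of degree $1$ with the currents
$\varrho$. Give $\psi_{ia}$ and $\psi^*_{ia}$ the weights $1-m+i$ and $m-i$, and the
{\it heights\/} $m-i$ and $i-m$; give $C^-$ the height zero. The weight spaces of
$\Fc'$ and of $\mathcal A$ are finite-dimensional and the weights are bounded below.

The positive height part $\mathfrak L$ of $\mathcal A_1/\di\mathcal A_0$, where the
subscripts indicate weights, is a nilpotent differential graded Lie superalgebra,
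and $\delta\mu+\frac12[\mu,\mu]=0$ in $\mathfrak L$. The map $\di$ is injective in
positive height, and the cohomology of $\mathcal A$ lies in degree zero. Hence
$H^1(\mathfrak L)=0$. The component of $\mu$ of least height thus equals
$\delta\theta$ for some $\theta\in\mathfrak L$, and conjugation by
$\exp\theta_{(0)}$ removes it, creating only terms of greater height. After
finitely many steps $\delta+\mu_{(0)}$ becomes $\delta$.

To justify this we must check that $\theta_{(0)}$ is locally nilpotent on
$C(M)\ot\Fc'$. The property passes to sums and quotients, so let $M=\VV_E$, which is
graded. The nonnegative modes of the generators of $C^-$ act locally finitely on
$C(M)$, while the negative modes raise the weight. So the weights in a cyclic
$C^-$-submodule of $C(M)$ are bounded below. Since $\theta_{(0)}$ preserves the total
weight, the iterates of a given vector involve only a finite-dimensional subspace
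of $\Fc'$. Since it raises the height, they eventually vanish.

Together with \eqref{way1} this gives
$H^\bullet(C(M))\ot\Fc'\cong H^\bullet(C_0(M))$, and (ii) follows.
\end{proof}

\subsection{The structure of $\Wc$}

Put $\wt\Oc=\Oc[\Wr(v)^{-1}]$. The product $D_nR$ is a monic differential operator
of order $m$, and the assignment $D_m\mapsto D_nR$ defines a $G$-equivariant
isomorphism $\z_m\ot\Pc\cong\wt\Oc$. Its inverse sends $P$ to the differential part
of $D_n^{-1}D_m$ and $\xi_s$ to $D_m^*v_s^\vee$. By Lemma~\ref{lem:ber} and
Propositions~\ref{prop:A} and~\ref{prop:ds}, we obtain an embedding
\begin{equation}\label{emb}
\Wc\hookrightarrow\z_m\ot\Bc=\wt\Oc^{\,\sharp}
\end{equation}
which takes $\Rc$ to $R$. It preserves weights if $w_k$, $v_s$, $\xi_s$,
$\phi_{as}$, $\phi^*_{as}$ are given the weights $k$, $0$, $m-n+1$, $1$, $n-1$.

By classical invariant theory, $\Oc^G$ is generated by the derivatives of the $w_k$
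and the elements $p_{kl}=\sum_sv_s^{(k)}\xi_s^{(l)}$. Since
$R=P+\sum_k\di^{-k-1}p_{k0}$, the coefficients of $R$ generate $\Oc^G$ as a
differential algebra.

\begin{thm}\label{thm:W}
The image of \eqref{emb} is $\Oc^\sharp=(\Oc\ot A)^G$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:sharp}(i) the image is $\Oc_1^\sharp$ for a differential
subalgebra $\Oc_1\subset\wt\Oc$. This subalgebra contains the coefficients of $R$, so
$\Oc^G\subset\Oc_1^G$.

The space $\Oc_1^G$ is isomorphic to the space of $\gl_n$-invariants in
$\Wc/I_-\Wc$. In weights at most $m+1$, these invariants are counted by the monomials
in the derivatives of $u_1,\dots,u_m$ and one more element $\sum G_a^+G_a^-$ of weight
$m+1$. So in this range the Hilbert series is that of a polynomial ring with $k$
variables of weight $k$ for each $k$. The same holds for $\Oc^G$, because the $p_{kl}$
with $k+l\leqslant n$ are algebraically independent. Hence
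\begin{equation}\label{low}
\Oc_1^G\ \text{ and }\ \Oc^G\ \text{ coincide in weights at most }m+1.
\end{equation}

Choose the generators \eqref{gens} equivariantly under $\gl_n$, and replace $u_k$ and
$G_a^\pm$ by their primary components. By induction on the weight, the new elements
still generate $\Wc$. Now $u_k\in\Oc^G$ by \eqref{low}. Comparing weights, we see that
$G_a^+$ is a nonzero multiple of $\psi_a=\sum v_s\phi_{as}$. Furthermore,
$G_a^-=\sum\eta_s\phi^*_{as}$, where the $\eta_s\in\wt\Oc$ are nonzero, have weight
$m-n+1$ and transform under $G$ like the $\xi_s$. Thus $\Oc_1$ is generated by $\Oc^G$
and the $v_s$ and $\eta_s$.

For $0\leqslant k\leqslant n$ the invariant $\sum_sv_s^{(k)}\eta_s$ has weight at most
$m+1$, so it lies in $\Oc$ by \eqref{low}. By Cramer's rule, the product of $\eta_s$
with any maximal minor of the $(n+1)\times n$ matrix $[v_s^{(k)}]$ lies in $\Oc$. These
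minors are coprime, and so $\eta_s\in\Oc$. Considering the weight and the action of $G$,
we conclude that $\eta$ is a nonzero multiple of $\xi$. Therefore $\Oc_1=\Oc$.
\end{proof}

\begin{cor}\label{cor:center}
The assignment $\Rc\mapsto R$ defines an isomorphism $\z\cong\Oc^G$. In particular,
$\z$ is generated by the elements $b_{kk}$ and their derivatives.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:ber} and Proposition~\ref{prop:ds}(i), the map $\z\to\Wc$ is
injective. Its image commutes with the $I_{ab}$ and hence lies in $\Oc^G$. The image
contains the coefficients of $R$.
\end{proof}

\subsection{Localization of the vacuum module}

Using Corollary~\ref{cor:center}, define
\[
\De=\Wr(v)\Wr(\xi)=\det\,[p_{kl}]_{k,l=0}^{n-1}\in\z.
\]

\begin{thm}\label{thm:loc}
The embedding \eqref{ff} induces an isomorphism $V[\De^{-1}]\cong\wt V[\De^{-1}]$.
\end{thm}

\begin{proof}
We imitate Kac's typicality calculation. Let $\Omega=\prod_{i,a}e_{ai}[-1]\in V$, a
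vector of conformal weight $mn$ and charge $-mn$. A vector of $V$ of charge $-k$ has
conformal weight at least $k$. So $\Omega$ is killed by $t\g_{\bar0}[t]$ and by the
$e_{jb}[r]$ with $r\geqslant2$. Write $\Omega=\pm e_{bj}[-1]\Omega'$. Then
$e_{jb}[1]\Omega'=0$, since twice the root of $e_{jb}$ is not the sum of the roots of
two distinct elements $e_{ia}$. Hence
\[
e_{jb}[1]\,\Omega=\pm\big(e_{jj}[0]+e_{bb}[0]+n-m\big)\,\Omega'=0.
\]

Thus the image of $\Omega$ in $\wt V$ contains no derivatives of the $\psi^*_{ia}$. In
view of its charge, it equals $\De'\prod\psi^*_{ia}$ for a nonzero
$\De'\in V_m\ot V_n$ of weight $mn$. The vectors $\Omega$ and $\prod\psi^*_{ia}$
transform under $\g_{\bar0}[t]$ by the same character, so $\De'$ is central. Applying
the operators $e_{jb}[0]$, we find that $\De'$ and all the $\De'\psi^*_{ia}$ lie in $V$.
By \eqref{ff}, this proves the theorem with $\De'$ in place of $\De$.

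The vector $\De'\psi^*_{ma}\in V$ is a cocycle. By \eqref{phi} and
Theorem~\ref{thm:W}, it follows that $\De'v_s^\vee\in\Oc$. So the irreducible
polynomial $\Wr(v)$ divides $\De'$. The quotient transforms under $G$ like $\Wr(\xi)$,
and is therefore an $\Oc^G$-linear combination of determinants formed by derivatives
of the vector $\xi$. Its weight $mn-\binom n2$ is that of $\Wr(\xi)$, which is the
unique such determinant of least weight. Thus $\De'$ is a nonzero multiple of $\De$.
\end{proof}

\section{Spherical modules}

For $M\in\Cc$ the $\Wc$-module $\Psi(M)$ belongs to $\Kc_n$. By Theorem~\ref{thm:W}
and Proposition~\ref{prop:sharp}(ii), the formula
\[
\Psi(M)=\Phi(M)^\sharp
\]
defines an equivariant $\Oc$-module $\Phi(M)$. The functor $\Phi$ is exact, commutes
with direct sums and has the kernel $\Nc$. It respects the Fourier coefficients of the
elements of $\z=\Oc^G$, and $\Phi(V)=\Oc$.

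\subsection{Finiteness properties}

\begin{lem}\label{lem:unr}
Given a connection on $B((z))^m$, there are finitely generated ideals
$\ag_1\supset\ag_2\supset\cdots$ of $B$ such that a homomorphism $B\to B'$ makes the
connection unramified if and only if it kills some $\ag_k$. These ideals commute with
base change and are unchanged by constant gauge transformations.
\end{lem}

\begin{proof}
The lattices between $z^kB[[z]]^m$ and $z^{-k}B[[z]]^m$ are the points of a projective
subscheme of the affine Grassmannian. Those preserved by the connection form a closed
subscheme $Z_k$ of finite presentation over $B$. Locally on the base, such a lattice
has a horizontal basis, and then it is the span of all horizontal sections. Hence a
preserved lattice is unique, and it exists exactly when the connection is unramified.
So $Z_k\to\Spec B$ is a proper monomorphism of finite presentation, that is, a closed
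embedding with a finitely generated ideal $\ag_k$.
\end{proof}

Thus an injective change of rings does not affect the property of being unramified.
Unramified modules are closed under sums, submodules and quotients.

Let $S_N$ be the polynomial ring in the coefficients of the powers $z^k$,
$k\geqslant-N$, in $w(z)$, $v(z)$ and $\xi(z)$. Any $S_N$-module is an $\Oc$-module on
which the other coefficients act by zero. Call an equivariant $\Oc$-module
{\it coherent\/} if it is a finitely presented $S_N$-module for some $N$, and hence for
all larger $N$.

\begin{lem}\label{lem:coh}
The modules $\Phi(\VV_E)$ are coherent.
\end{lem}

\begin{proof}
Coherent modules are closed under extensions, so let $\VV_E$ be a Weyl module. For
each generator $g$ in \eqref{gens} and each $k\geqslant0$, expand $g_{(k)}\wt e$ in the
basis \eqref{pbw}. We claim that these expansions are defining relations for
$\Psi(\VV_E)$.

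Indeed, assign to any monomial in the modes, applied to $\wt e$, the sum of the weights
of $\wt e$ and of the generators involved. Both the commutators of modes and our
relations lower this number. By induction, any $\Wc$-module generated by vectors
satisfying the relations is spanned by the ordered monomials. Given such vectors $x_e$
in a module $N$, the submodule of $\Psi(\VV_E)\oplus N$ generated by the pairs
$(\wt e,x_e)$ is therefore the graph of a homomorphism.

For large $k$ the relations read $g_{(k)}\wt e=0$. So any given family of vectors in any
module satisfies all but finitely many of them. Hence $\Hom(\Psi(\VV_E),-)$ commutes
with filtered colimits, and so does $\Hom(\Phi(\VV_E),-)$. Every equivariant
$\Oc$-module is a filtered colimit of coherent ones. Thus $\Phi(\VV_E)$ is a direct
summand of a coherent module.
\end{proof}

\subsection{Typical modules}

Write $\De(z)=\sum\De_lz^l$. Call a module over a vertex superalgebra with the central
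element $\De$ {\it typical\/} if, for some $j$, the operator $\De_j$ is invertible, the
$\De_l$ with $l<j$ are nilpotent, and almost all of the latter vanish. Then $\De(z)$ has
an inverse whose coefficients are polynomials in the $\De_l$ and $\De_j^{-1}$. So typical
modules, and homomorphisms between them, extend uniquely to the localization at $\De$.

\begin{prop}\label{prop:typ}
The functor $\Phi$ restricts to an equivalence between the typical objects of $\Cc$ and
the typical objects of $\Dc$.
\end{prop}

\begin{proof}
Every $\wt V$-module has the form $M_0\ot\Fc$. Hence, by Theorem~\ref{thm:loc}, the
functor $M_0\mapsto M_0\ot\Fc$ identifies the typical spherical $V_m\ot V_n$-modules with
the typical objects of $\Cc$.

The Main Theorem of \cite{FG} states that $\Psi_0$ is an equivalence between spherical
$V_m$-modules and the $\z_m$-modules on which the equation $D_my=0$ is unramified. It is
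formulated there for simple groups. The form for $GL_m$ results from adjoining the
central trace current, whose integrability means that the determinant connection is
unramified.

The equivalence transports a commuting action of $\wh\gl_n$. It also preserves and
reflects the property that this action is smooth and spherical. Indeed, this property
says that the object is a union of subobjects, each killed by the annihilator in
${\rm U}(\gl_n[t])$ of a finite-dimensional $GL_n[[t]]$-module.

Now tensor with $\Fc_n$ and apply Proposition~\ref{prop:ds}(i) and
Proposition~\ref{prop:sharp}(ii) with $\Qc=\wt\Oc$. We find that $\Phi$ identifies the
typical objects of $\Cc$ with the typical equivariant $\wt\Oc$-modules on which $D_my=0$
is unramified. As $\Oc\subset\wt\Oc\subset\Oc[\De^{-1}]$, typical modules over $\Oc$ and
over $\wt\Oc$ are the same.

It remains to compare the two connections when $\Wr(v)$ is invertible. Applying $D_n$ to
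the first equation of \eqref{system} gives $D_my=0$. The derivatives of orders
$0,\dots,n-1$ of that equation give an invertible linear change from the coordinates of
\eqref{system} to $y,\dots,y^{(m-1)}$. So the connections are isomorphic, and by
Lemma~\ref{lem:unr} the two notions of an unramified module agree.
\end{proof}

Suppose that $\De_l$ acts by zero on a module $X$ for $l\ll0$; this holds if $X$ is
finitely generated. Then the modules
\[
X_{j,k}=\Big(X\Big/\sum_{l<j}\De_l^{\,k}X\Big)[\De_j^{-1}],\qquad j\in\ZZ,\quad k\geqslant1,
\]
are typical, and they vanish for $j\ll0$. For finitely generated $M\in\Cc$ we have
$\Phi(M_{j,k})=\Phi(M)_{j,k}$.

\begin{lem}\label{lem:sep}
If $X$ is coherent, then the map $X\to\bigoplus_{j\leqslant j_0}X_{j,k}$ is injective for
suitable $j_0$ and $k$.
\end{lem}

\begin{proof}
Write $X=S_N\ot_SX_0$, where $S\subset S_N$ is the polynomial ring in finitely many of the
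variables and $X_0$ is a finitely generated $S$-module. Substitute $w=0$ and
$v_s=\xi_s=z^{c+s}$ with a large integer $c$. Then all variables of $S$ vanish, but
$\De(z)\ne0$. So some $\De_{j_0}$ contains a monomial in the remaining variables only.
Since $\De_{j_0}$ is a homogeneous polynomial, the coefficient of this monomial over $S$ is
a nonzero constant. Hence $\De_{j_0}$ lies in no ideal $\p S_N$ with $\p\subset S$ prime,
and so it is not a zero divisor on $X$.

Enlarge $S$ so that it contains all $\De_l$ with $l\leqslant j_0$. By primary decomposition,
$X_0$ embeds in a finite direct sum of $\p$-coprimary quotients, where $\De_{j_0}\notin\p$
for each $\p$. Let $j$ be the least index with $\De_j\notin\p$. On the corresponding quotient
$\De_j$ is injective and the $\De_l$ with $l<j$ are nilpotent. So for large $k$ the kernel of
$X_0\to(X_0)_{j,k}$ maps to zero in this quotient. This proves the assertion for $X_0$, and
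$S_N$ is flat over $S$.
\end{proof}

\subsection{The equivalence of categories}

\begin{thm}\label{thm:main}
Let $m\geqslant n\geqslant1$. The functor $\Phi$ takes values in $\Dc$ and induces an
equivalence $\Cc/\Nc\cong\Dc$, under which the Berezinian operator $\Rc$ acts as the operator
$R$ of \eqref{R}. If $n=1$, then $\Nc=0$ and $\Phi:\Cc\to\Dc$ is an equivalence.
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:coh} and~\ref{lem:sep}, the module $\Phi(\VV_E)$ embeds in a sum of
modules $\Phi((\VV_E)_{j,k})$. These are unramified by Proposition~\ref{prop:typ}. Every
$M\in\Cc$ is a quotient of a sum of modules $\VV_E$, so $\Phi(M)\in\Dc$.

Next we show that
\begin{equation}\label{lift}
\text{every subobject }X'\subset\Phi(M)\text{ equals }\Phi(M')
\text{ for a submodule }M'\subset M.
\end{equation}
Since $\Phi$ preserves sums of subobjects, we may assume that $X'$ is finitely generated. It
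is then the image of a finitely generated subobject of $\Phi(\VV_E)$ under the map induced by
some homomorphism $\VV_E\to M$. Since $\Phi$ preserves images, we may assume that $M=\VV_E$.

Now $X=\Phi(M)/X'$ is coherent; choose $j_0$ and $k$ for it as in Lemma~\ref{lem:sep}. The
surjection $\Phi(M_{j,k})\to X_{j,k}$ is a morphism between typical objects of $\Dc$. By
Proposition~\ref{prop:typ} it comes from a homomorphism $M_{j,k}\to N_j$ in $\Cc$. Let $M'$ be
the kernel of $M\to\bigoplus_{j\leqslant j_0}N_j$. Then $\Phi(M')$ is the kernel of the
composition $\Phi(M)\to X\to\bigoplus X_{j,k}$, which is $X'$. This proves \eqref{lift}.

By \eqref{lift} and exactness, the essential image of $\Phi$ is closed under subobjects,
quotients and direct sums. It contains the typical objects of $\Dc$, and hence the coherent
objects of $\Dc$ by Lemma~\ref{lem:sep}. By Lemma~\ref{lem:unr}, every object of $\Dc$ is a
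quotient of a direct sum of coherent objects $(S_N/\ag_k)\ot E_\la$. So $\Phi$ is essentially
surjective.

The induced functor on $\Cc/\Nc$ is exact and kills no nonzero object, so it is faithful. By
\eqref{lift}, the graph of a morphism $\Phi(M)\to\Phi(N)$ equals $\Phi(M')$ for some
$M'\subset M\oplus N$. The projection $M'\to M$ has its kernel and cokernel in $\Nc$. Thus the
diagram $M\leftarrow M'\to N$ defines a morphism in $\Cc/\Nc$ which induces the given one, and
the functor is full.

If $n=1$, then any $M\in\Cc$ belongs to $\Kc_m$ as a $\wh\gl_m$-module. By Lemma~\ref{lem:ss} it
is a direct sum of Weyl modules, and these have nonzero reduction. Hence $\Nc=0$.
\end{proof}

\subsection{Irreducible modules}

For a finite-dimensional subspace $U\subset\CC((z))$, let $D_U$ be the monic differential
operator of order $\dim U$ whose adjoint has the kernel $U$.

\begin{cor}\label{cor:irr}
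The isomorphism classes of generic irreducible modules in $\Cc$ are in bijection with the triples
$(U,U',E)$. Here $U,U'\subset\CC((z))$ are subspaces of dimensions $m-r$ and $n-r$ for some
$0\leqslant r\leqslant n$, with $U\cap U'=0$, and $E$ is an irreducible rational representation
of $GL_r$, taken up to isomorphism. The operator $\Rc(z)$ acts on the corresponding module as
$D_{U'}^{-1}D_U$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, the functor $\Phi$ takes non-isomorphic generic irreducible modules to
non-isomorphic simple objects of $\Dc$. To see that all simple objects occur, it suffices to show
that a generic module $M$ has a generic irreducible subquotient. This is clear if $m=1$.

Let $m\geqslant2$ and regard $M$ as an $\wh\sll_m$-module of the noncritical level $n-m$. The
Sugawara operator $L_0$ acts locally finitely on $M$, and its reduced version acts locally
finitely on $\Psi_0(M)$. Choose $h$ such that the generalized eigenspace $\Psi_0(M)_h$ is nonzero.
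The Weyl module of highest weight $\mu$ has the lowest eigenvalue $(\mu,\mu+2\rho)/2n$, where
$\rho$ now refers to $\sll_m$. For its reduction the lowest eigenvalue is smaller by $(\mu,\rho)$,
and so it still tends to infinity with $\mu$. Spherical $\wh\sll_m$-modules have ascending
filtrations by quotients of Weyl modules. Hence there is a number $d$ such that $\Psi_0(N)_h=0$
whenever all eigenvalues of $L_0$ on $N$ exceed $d$.

Among the $\wh\sll_m$-submodules $N\subset M$ with $\Psi_0(N)_h\ne0$, choose one for which the sum
$N_{\leqslant d}$ of the generalized eigenspaces with eigenvalues at most $d$ has the least
dimension. This dimension is finite, and we may assume that $N_{\leqslant d}$ generates $N$. Every
proper submodule $N'\subset N$ then has $\Psi_0(N')_h=0$, so every nonzero quotient of $N$ has
nonzero reduction. The $\wh\g$-module generated by $N$ is finitely generated, and $N$ has nonzero
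image in any irreducible quotient of it. Such a quotient is generic.

It remains to list the simple objects $X$ of $\Dc$. Such an object is a finitely generated
$S_N$-module. Its support is closed and $G$-stable, and contains a $\CC$-point $(w,v,\xi)$ because
$S_N$ has countable dimension. Let $n-r$ be the rank of the tensor
$\sum v_s\ot\xi_s\in\CC((z))\ot\CC((z))$. Regard $\xi$ as a map into $\CC^n$ and $v$ as a map out
of $\CC^n$, and choose a basis adapted to ${\rm im}\,\xi$ and $\ker v$. A one-parameter subgroup of
$G$ then contracts the point to one where $v_s=\xi_s=0$ for $s>n-r$, while each of the families
$v_1,\dots,v_{n-r}$ and $\xi_1,\dots,\xi_{n-r}$ is linearly independent.

The orbit of this point is the variety of pairs of matrices, of sizes $(n-r)\times n$ and
$n\times(n-r)$, whose product is the identity. It is closed, isomorphic to $G/GL_r$, and determined
by $R$. The restriction of $X$ to the orbit is a nonzero quotient of $X$, hence equals $X$. So $X$
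is the homogeneous bundle attached to an irreducible $GL_r$-module $E$. Conversely, each such bundle
is simple.

Let $D'$ be the monic operator with the kernel spanned by $v_1,\dots,v_{n-r}$, and put $D=D'R$. At
our point the system \eqref{system} is the direct sum of $Dy=0$ and a trivial connection of rank
$r$. It is unramified exactly when $D=D_U$ for a subspace $U$ of dimension $m-r$. Also $D'=D_{U'}$
with $\dim U'=n-r$. The series $\xi_1,\dots,\xi_{n-r}$ are the images under $D^*$ of a basis of $U'$,
so their independence means that $U\cap U'=0$. Each pair $(U,U')$ with this property arises from
exactly one orbit.
\end{proof}

\begin{remark}\label{rem:last}
(i)\quad If $r=0$, then $\De(z)\ne0$, so all modules with the given central character are typical.
By Proposition~\ref{prop:typ}, the spherical ones are the direct sums of copies of a single
irreducible module. This module is the tensor product of $\Fc$ and the irreducible spherical modules
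over $\wh\gl_m$ and $\wh\gl_n$ with the opers $D_U$ and $D_{U'}$.

(ii)\quad Theorem~\ref{thm:loc} does not involve integrability. It shows that $M_0\mapsto M_0\ot\Fc$
is an equivalence between the categories of all typical smooth modules over $V_m\ot V_n$ and over $V$,
with arbitrary singularities of the central character.

(iii)\quad For $m=n\geqslant2$ the supertrace maps $\wh\g$ onto a Heisenberg algebra. Its vacuum Fock
module is an irreducible spherical module on which $\wh\sll_m$ acts trivially, so it lies in $\Nc$.
Thus the passage to the quotient in Theorem~\ref{thm:main} cannot be omitted in general.
\qed
\end{remark}

\end{document}
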